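\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\Qa}{\textup{\textbf{(Q1)}}}
\newcommand{\Qb}{\textup{\textbf{(Q2)}}}
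\newcommand{\Ea}{\textup{\textbf{(E1)}}}
\newcommand{\Eb}{\textup{\textbf{(E2)}}}

\begin{document}

\title[Completeness for unitary spin chains]{Completeness of the Bethe ansatz for\\[.1cm] unitary $\mathfrak{u}(p,q|n)$ spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the periodic homogeneous spin chain built on an arbitrary irreducible unitary highest-weight module over $\mathfrak{u}(p,q|n)$, non-integer highest weights included. Every joint eigenspace of the transfer matrices is shown to be a single irreducible module. These eigenspaces correspond bijectively to the solutions of an explicit system of equations for Baxter polynomials, and the Bethe algebra of each multiplicity space is the coordinate ring of that system. Our approach combines a transposition of weights with a smooth local model for difference operators. As an application, we prove that the Bethe ansatz is complete, with simple spectrum, for the full one-loop spin chain of planar $\mathcal N=4$ super Yang--Mills theory.
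\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unitary modules over Lie superalgebras provide the state spaces of supersymmetric quantum systems, and for the real form $\mathfrak u(p,q|n)$ of $\gl_{p+q|n}$ they are now known. The finite-dimensional ones were classified by Gould and Zhang \cite{GZ90}, and those with integer highest weights by Furutsu and Nishiyama \cite{FN91}. The general case has been treated by Jakobsen \cite{Jak94}, G\"unaydin and Volin \cite{GV19}, Schmidt \cite{Sch26}, and Gould, Pulemotov, Rasmussen and Zhang \cite{GPRZ26}. Besides the oscillator modules, the list contains families with one or two continuous parameters.

Much of the interest in this list comes from integrable models. Each unitary module $V$ defines a periodic spin chain, with commuting transfer matrices acting on $V^{\otimes L}$. A continuous family of $\gl_{2|1}$-modules gives the correlated electron model of \cite{BGLZ95}. The field-strength multiplet of $\mathfrak u(2,2|4)$ gives the chain whose energies are the one-loop anomalous dimensions of planar $\mathcal N=4$ super Yang--Mills theory \cite{Bei04,BS03}. With the modules classified, the next question is to find the spectra of these chains. The Bethe ansatz proposes an answer, but its equations have spurious solutions and become singular on some genuine eigenstates. The \emph{completeness problem} asks for equations whose solutions match the eigenstates exactly.

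For rational chains, this problem was solved by Mukhin, Tarasov and Varchenko for the Heisenberg model \cite{MTV09a} and for vector representations of $\gl_N$ \cite{MTV14}, by Lu and Mukhin for $\gl_{1|1}$ \cite{LM21}, and by Chernyak, Leurent and Volin for vector representations of $\gl_{m|n}$ \cite{CLV22}. The general pattern expected for such results is formulated in \cite{Lu20}. Separation of variables applies to other finite-dimensional $\gl_N$-modules when the chain is twisted and generically inhomogeneous \cite{RV21}. Gaudin models on unitarisable modules, which are a degenerate limit of spin chains, are studied in \cite{CL25,CCL26}. For the $\mathcal N=4$ chain, Marboe and Volin \cite{MV18} proposed a system of equations on non-compact Young diagrams and found the expected number of solutions in many examples. We have found no completeness theorem in the literature for a periodic non-compact supersymmetric chain.

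Here, we solve the completeness problem for the periodic homogeneous chain on every unitary $\mathfrak u(p,q|n)$-module. Different modules and inhomogeneities at different sites are allowed, subject to a non-resonance condition. No genericity is assumed of the highest weights or of the Bethe roots. For the modules that we call rectangular, which include the field-strength multiplet, we also prove that the transfer matrices are diagonalisable and that all solutions of the equations are simple. We do not claim diagonalisability for other modules. Our equations differ in form from those of \cite{MV18}, and we do not compare the two systems.

The proof has two parts. The first replaces each multiplicity space by a space of singular vectors for an ordinary Lie algebra $\gl_N$ of large rank. This is a form of super duality \cite{CL10}, which is applied to Gaudin models in \cite{CL25,CCL26}. The idea that only an extended Young diagram matters, and not the algebra, goes back to \cite{MV18,GV19,CLV22}. For non-integer weights, the resulting $\gl_N$-modules are infinite-dimensional and the weight of the singular vectors need not be dominant, but unitarity supplies the inequalities needed to control them. The second part adds auxiliary sites, in the spirit of Korepin's generalised model \cite{Kor82}, and shows that the enlarged solution space is smooth even at singular configurations of Bethe roots. As in \cite{MTV14}, the states then form a free module of rank one over the functions on a smooth space.

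We proceed as follows. Sections \ref{sec:unitary} and \ref{sec:chains} review unitary modules and spin chains. The main results are Theorems \ref{thm:main} and \ref{thm:herm} in Section \ref{sec:main}. Section \ref{sec:transp} reduces the first of them to a statement about $\gl_N$, and Section \ref{sec:local} constructs the local model. The necessity and sufficiency of our equations are established in Sections \ref{sec:nec} and \ref{sec:suff}. In Section \ref{sec:herm}, we prove Theorem \ref{thm:herm} and treat the $\mathcal N=4$ chain.
\medskip

\noindent\textbf{Convention.} The ground field is $\C$, and $\Z_+=\{0,1,2,\dots\}$. A \emph{class} is a coset of $\Z$ in $\C$. The conjugate of a partition $\alpha$ is $\alpha'$, and $\one=(1,\dots,1)$. The shift operator is $(\tau f)(u)=f(u-1)$. The degree of a rational function is its order of growth at infinity. Products of non-commuting factors are written with the index increasing to the right. For $\gl_N$, we denote by $L(\lambda)\subseteq\nabla(\lambda)$ the simple and dual Verma modules of highest weight $\lambda$, and by $X^\sing_\nu$ the space of singular vectors of weight $\nu$ in a module $X$. We write $\nu'\geq\nu$ if $\nu'-\nu$ is a sum of positive roots.

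\section{Unitary modules}\label{sec:unitary}

\subsection{Top weights}

Let $p,q,n\geq1$ and $\g=\gl_{p+q|n}$. We index the matrix units $E_{ij}$ by the ordered set $P\sqcup M\sqcup Q$, where $P$ and $Q$ consist of $p$ and $q$ even indices, and $M$ of $n$ odd indices. The real form $\mathfrak u(p,q|n)$ corresponds to the star-operation
\begin{equation}\label{eq:star}
 E_{ij}^\star=\sigma_i\sigma_jE_{ji},\qquad \sigma_i=-1\ \ (i\in P),\qquad \sigma_i=1\ \ (i\notin P).
\end{equation}
By a \emph{unitary module}, we mean a simple highest-weight $\g$-module with a positive-definite contravariant Hermitian form, as classified in \cite[Theorem 4.2]{GPRZ26}.

Let $\mathfrak l=\gl_p\oplus\gl_n\oplus\gl_q$ be the block-diagonal subalgebra, and $\mathfrak u$ the strictly block-upper-triangular one. A unitary module $V$ is determined by the finite-dimensional simple $\mathfrak l$-module $V^{\mathfrak u}$. We call the highest weight
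$$
 \Lambda=(a_1,\dots,a_p;\,w_1,\dots,w_n;\,b_1,\dots,b_q)
$$
of $V^{\mathfrak u}$ the \emph{top weight} of $V$, and write $V=V_\Lambda$. We need the following part of the classification.

\begin{lemma}\label{lem:unit}
Let $V_\Lambda$ be unitary, and set $\kappa_-=-a_1-w_1$ and $\kappa_+=w_n+b_q$.
\begin{enumerate}
\item[\rm(1)] Every weight $(a';w';b')$ of $V_\Lambda$ is real, and $a'_i+w'_\mu\leq0\leq w'_\mu+b'_j$ for all $i,\mu,j$.
\item[\rm(2)] We have $\kappa_+\geq\#\{j\,|\,b_j>b_q\}$, and either $\kappa_+\in\Z$ or $\kappa_+>q-1$.
\item[\rm(3)] We have $\kappa_-\geq\#\{i\,|\,a_i<a_1\}$, and either $\kappa_-\in\Z$ or $\kappa_->p-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is \cite[Lemma 3.1]{GPRZ26}. The vector of weight $\Lambda$ generates a type-1 unitary $\gl_{n|q}$-module and a type-2 unitary $\gl_{p|n}$-module. We apply the classification of these in \cite{GZ90}, restated in \cite[Theorems 3.5 and 3.7]{GPRZ26}. For the first module, it gives $\kappa_+>q-1$, or $\kappa_+=j-1$ for some $j$ with $b_j=b_q$. For the second, it gives $\kappa_->p-1$, or $\kappa_-=p-i$ for some $i$ with $a_i=a_1$.
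\end{proof}

\subsection{Transposed weights}

A pair of real numbers $(a,b)$ is a \emph{base} for $\Lambda$ if
$$
 \alpha=(a-a_p,\dots,a-a_1),\qquad \beta=(b_1-b,\dots,b_q-b)
$$
are partitions. For an integer $r>\max\{\alpha_1,\beta_1\}$, we put $N=2r+n$ and define the \emph{transposed weight}
\begin{equation}\label{eq:transp}
 \Lambda^{\rm t}=(-a-\alpha'_r,\dots,-a-\alpha'_1,\ w_1,\dots,w_n,\ -b+\beta'_1,\dots,-b+\beta'_r)\in\mathbb R^N.
\end{equation}
We call $(a_1,b_q)$ the \emph{minimal base}. By Lemma \ref{lem:unit}, the transposed weight of a unitary module relative to its minimal base is non-increasing.

\section{Spin chains}\label{sec:chains}

\subsection{Transfer matrices}

Let $V^{(1)},\dots,V^{(L)}$ be unitary modules, let $z_1,\dots,z_L\in\C$, and set $\cH=V^{(1)}\otimes\dots\otimes V^{(L)}$. Put $s_i=1$ for odd indices and $s_i=-1$ for even indices. The monodromy matrix is
$$
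 T(u)=\mathcal L^{(1)}(u)\cdots\mathcal L^{(L)}(u),\qquad
 \mathcal L^{(k)}_{ij}(u)=(u-z_k)\delta_{ij}+s_iE^{(k)}_{ij},
$$
where $E_{ij}^{(k)}$ acts on the $k$th factor. With $Z_{ij}=T_{ij}(u)\tau$, the Berezinian of $1-Z$ is the product of quasi-minors
\begin{equation}\label{eq:Ber}
 \mathbb D=\prod_i\Big(1-\sum_{l\geq0}\ \sum_{j_1,\dots,j_l<i}Z_{ij_1}Z_{j_1j_2}\cdots Z_{j_li}\Big)^{s_i}.
\end{equation}
This power series in $\tau$ does not depend on the ordering of the indices \cite[Section 3]{HM20}. Its coefficients are the \emph{transfer matrices}. They are polynomial in $u$, and they commute with each other and with $\g$ \cite{MR14,Lu23}. These statements hold for arbitrary modules over any general linear Lie superalgebra.

By unitarity, $\cH=\bigoplus_\Lambda V_\Lambda\otimes\cM_\Lambda$ with finite-dimensional multiplicity spaces $\cM_\Lambda$. The \emph{Bethe algebra} $\mathcal B_\Lambda\subseteq\operatorname{End}\cM_\Lambda$ is generated by the coefficients of the transfer matrices.

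\subsection{Chains for $\gl_N$}

For $\gl_N$, we take all $s_i=1$ and absorb the $z_k$ into the highest weights. On a tensor product of submodules of $\nabla(\lambda^{(1)}),\dots,\nabla(\lambda^{(L)})$, the series \eqref{eq:Ber} is then a difference operator
\begin{equation}\label{eq:D}
 D=\sum_{k=0}^N(-1)^k\,\tm_k(u)\tau^k,\qquad
 \tm_N(u)=\prod_{i=1}^N\varphi_i(u-i+1),\qquad \varphi_i(u):=\prod_{k=1}^L(u+\lambda^{(k)}_i).
\end{equation}
Here, $\tm_k$ is the sum of the principal quantum minors of $T(u)$ of size $k$, and $\tm_0=1$. An \emph{eigenvalue} is the scalar difference operator by which $D$ acts on a joint eigenvector. Its \emph{multiplicity} is the dimension of the generalised eigenspace.

For a tuple $y=(y_1,\dots,y_{N-1})$ of nonzero rational functions, with $y_0=y_N=1$, we define
\begin{equation}\label{eq:Dy}
 D_y=\prod_{i=1}^N(1-\chi_i(u)\tau),\qquad
 \chi_i(u)=\varphi_i(u)\,\frac{y_{i-1}(u+1)\,y_i(u-1)}{y_{i-1}(u)\,y_i(u)}.
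\end{equation}
Its last coefficient is the one in \eqref{eq:D}. The \emph{weight} $\nu$ of $y$ is given by
$$
 \nu_i=\sum_k\lambda_i^{(k)}+\deg y_{i-1}-\deg y_i,
$$
so that $\chi_i=u^L(1+\nu_i/u+\cdots)$. Conversely, $\nu$ determines the degrees $d_i=\deg y_i$.

A tuple of polynomials is \emph{separated} if the roots of $y_1\cdots y_{N-1}$ are simple, lie in distinct classes, and avoid the classes of the roots of the $\varphi_i$. For such a tuple, $\sum_i\chi_i$ is a polynomial if and only if the \emph{Bethe equations}
\begin{equation}\label{eq:BAE}
 \frac{\varphi_i(\xi)}{\varphi_{i+1}(\xi)}\,
 \frac{y_{i-1}(\xi+1)\,y_i(\xi-1)\,y_{i+1}(\xi)}{y_{i-1}(\xi)\,y_i(\xi+1)\,y_{i+1}(\xi-1)}=-1
\end{equation}
hold for every root $\xi$ of every $y_i$. A separated solution is \emph{non-degenerate} if the Jacobian of \eqref{eq:BAE} with respect to the roots is nonzero. We shall use the following known results.

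\begin{proposition}\label{prop:known}
Let $\cV=L(\lambda^{(1)})\otimes\dots\otimes L(\lambda^{(L)})$.
\begin{enumerate}
\item[\rm(1)] Suppose $\lambda^{(k)}=\pi^{(k)}-z_k\one$ for partitions $\pi^{(k)}$. Then every eigenvalue on $\cV^\sing_\nu$ equals $D_y$ for a tuple $y$ of rational functions of weight $\nu$.
\item[\rm(2)] For fixed partitions $\pi^{(k)}$ and generic $z_k$, these eigenvalues have multiplicity one.
\item[\rm(3)] For arbitrary $\lambda^{(k)}$, if $y$ is a non-degenerate separated solution of \eqref{eq:BAE} of weight $\nu$, then $D_y$ is an eigenvalue on $\cV^\sing_\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) and (2), divide $T(u)$ by $\prod_k(u-z_k)$. By fusion \cite[Section 6.5]{Mol07}, $\cV$ is then a subquotient of a tensor product of evaluation vector representations, whose composition factors do not depend on the order of the factors. By \cite[Theorem 6.3]{MTV14}, each eigenvalue therefore annihilates polynomials of degrees $\nu_i+\sum_kz_k+N-i$, $i=1,\dots,N$. Factorising it along the flag given by increasing degree proves (1).

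For (2), let $z_k=R\zeta_k$ with distinct real $\zeta_k$, and $u=Rx$. As $R\to\infty$, the normalised operator $R^ND$ tends to the column determinant of $\partial_x-\sum_kE^{(k)}/(x-\zeta_k)$. The coefficients of the latter have simple joint spectrum on $\cV^\sing_\nu$ \cite{MTV09b}, and this is an open condition.

In (3), the Bethe vector is singular and has eigenvalue $D_y$ \cite[Section 6]{MTV06}. It is nonzero because its pairing with the dual Bethe vector is a nonzero multiple of the Jacobian; see \cite{TV96} and \cite[Theorem 4.1]{HLPRS18}.
\end{proof}

\section{Main completeness result}\label{sec:main}

Fix a chain $\cH$ and a weight $\Lambda$ with $\cM_\Lambda\neq0$. Let $\Lambda^{(k)}$ be the top weight of $V^{(k)}$, and $(a^{(k)},b^{(k)})$ its minimal base. The weights of $V^{(k)}$ have their $P$-entries in $a^{(k)}-\Z_+$ and their $Q$-entries in $b^{(k)}+\Z_+$. Hence, $(a,b)=\sum_k(a^{(k)},b^{(k)})$ is a base for $\Lambda$. Using these bases and one sufficiently large $r$, we set
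$$
 \lambda^{(k)}=(\Lambda^{(k)})^{\rm t}-z_k\one,\qquad \nu=\Lambda^{\rm t}-\sum_kz_k\one,
$$
$$
 A(u)=\prod_k(u-z_k-a^{(k)}),\qquad B(u)=\prod_k(u-z_k-b^{(k)}).
$$
The chain is \emph{non-resonant} if, for all $k,l$, either $\lambda^{(k)}=\lambda^{(l)}$ or $\lambda^{(k)}_i-\lambda^{(l)}_j\notin\Z$ for all $i,j$. This does not depend on $r$. Every homogeneous chain, with $V^{(k)}=V$ and $z_k=0$ for all $k$, is non-resonant. So is every chain whose $z_k$ have distinct imaginary parts.

For a class $c$, let $m(c)$ be the number of sites $k$ such that $-\lambda_i^{(k)}\in c$ for some $i$. We call a tuple $y$ of monic polynomials a \emph{solution} if the operator \eqref{eq:Dy} satisfies the following two conditions:
\begin{enumerate}
\vspace{0.1cm}
\item[\Qa] The coefficients of $D_y$ are polynomials in $u$.
\vspace{0.2cm}
\item[\Qb] In the expansion $D_y^{-1}=\sum_{j\geq N}G_j(u)\tau^{-j}$, the poles of each $G_j$ in a class $c$ have order at most $m(c)$.
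\vspace{0.1cm}
\end{enumerate}
For a homogeneous chain, \Qb{} says that all poles have order at most $L$. Once the weight $\nu$ is fixed, these are polynomial equations in the coefficients of $y$. Indeed, \Qa{} is the vanishing of remainders on division by monic polynomials, and \Qb{} is then the vanishing of Laurent coefficients at fixed points. We denote by $\cQ_\nu$ the quotient of the polynomial ring in the coefficients of $y$ by these equations.

\begin{theorem}\label{thm:main}
Let $\cH$ be a non-resonant chain of unitary $\mathfrak u(p,q|n)$-modules.
\begin{enumerate}
\item[\rm(1)] For each $\Lambda$ with $\cM_\Lambda\neq0$, there is an isomorphism $\cQ_\nu\cong\mathcal B_\Lambda$ under which
\begin{equation}\label{eq:main}
 \mathbb D\big|_{\cM_\Lambda}=(1-A(u)\tau)^{-p-r}\,D_y\,(1-B(u)\tau)^{-q-r}.
\end{equation}
The algebra $\cQ_\nu$ is locally a complete intersection, and $\cM_\Lambda$ is a free $\cQ_\nu$-module of rank one.
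\item[\rm(2)] Every joint eigenspace of the transfer matrices on $\cH$ is a simple $\g$-module. The eigenspaces isomorphic to $V_\Lambda$ correspond bijectively, through \eqref{eq:main}, to the solutions of weight $\nu$.
\end{enumerate}
\end{theorem}

In particular, $\mathcal B_\Lambda$ is maximal commutative, and the number of solutions counted with multiplicity is $\dim\cM_\Lambda$.

We call a unitary module \emph{rectangular} if its transposed weight, relative to the minimal base, has at most two distinct entries. Examples are the field-strength multiplet of Section \ref{sec:SYM} and the continuous families with top weights $(-\kappa\one;0;0)$, $\kappa>p-1$, and $(-\kappa\one;\kappa\one;0)$, $\kappa>q-1$.

\begin{theorem}\label{thm:herm}
Let $V^{(1)}=\dots=V^{(L)}$ be rectangular, and let all $z_k$ have real part zero. Then each $\cQ_\nu$ is reduced. Thus, there are exactly $\dim\cM_\Lambda$ distinct solutions of weight $\nu$, and $\cH$ is the direct sum of its joint eigenspaces.
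\end{theorem}

\begin{remark}
Condition \Qb{} removes the spurious singular solutions. Take, for instance, $N=2$, $\lambda^{(k)}=(1,0)$ and $y_1=u(u+1)f(u)$, where $f$ has no integer roots. Then \Qb{} asks that $u^L$ divide $\tm_1(u)\tm_1(u-1)-\tm_2(u)$. This means $f(-2)f(-1)=(-1)^Lf(0)f(1)$, which is the criterion of Nepomechie and Wang \cite{NW13}.
\end{remark}

\begin{remark}
The statements and proofs also apply when $p=0$, after deleting the first $r$ entries of \eqref{eq:transp} and the factor containing $A$. This covers the modules used in \cite{BGLZ95}.
\end{remark}

\section{Transposition}\label{sec:transp}

Here, we reduce Theorem \ref{thm:main} to a statement about the $\gl_N$-chain $\cV=\bigotimes_kL(\lambda^{(k)})$.

\subsection{Comparison of multiplicity spaces}

\begin{proposition}\label{prop:transp}
There is a linear isomorphism $\cM_\Lambda\cong\cV^\sing_\nu$ under which
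$$
 \mathbb D=(1-A\tau)^{-p-r}\,D\,(1-B\tau)^{-q-r}.
$$
\end{proposition}
\begin{proof}
Let $P'$ and $Q'$ each consist of $r$ new odd indices, and put $\tilde P=P\cup P'$ and $\tilde Q=Q\cup Q'$. Let $\tilde\g\supset\tilde{\mathfrak l}\oplus\tilde{\mathfrak u}$ be the general linear Lie superalgebra and the parabolic subalgebra defined by the blocks $\tilde P,M,\tilde Q$. Write $U_-$ and $U_+$ for the natural modules of the first and last blocks, and $\C_a$ for the character $a\operatorname{Str}$ of a block. To a top weight with base $(a,b)$, we attach the simple $\tilde{\mathfrak l}$-module
\begin{equation}\label{eq:W}
 W=\big(\C_a\otimes\mathbb S_\alpha(U_-^*)\big)\otimes L(w)\otimes\big(\C_b\otimes\mathbb S_\beta(U_+)\big),
\end{equation}
where $\mathbb S_\alpha$ is the Schur functor. Let $\tilde V^{(k)}$ be the simple quotient of the $\tilde\g$-module parabolically induced from the module attached to $\Lambda^{(k)}$, and let $\tilde\cH=\bigotimes_k\tilde V^{(k)}$.

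The opposite nilradical is built from $U_-^*$, $U_+$ and $\gl_n$-modules, and the tensor powers of $U_-^*$ and of $U_+$ are semisimple \cite{BR87}. So each $X\in\{\tilde V^{(k)},\tilde\cH\}$ is a direct sum of modules of the form \eqref{eq:W}, with one fixed base and varying $\alpha,w,\beta$. In particular, the eigenvalues of $E_{jj}$ on $X$ are at most its value on $\C_a$ for $j\in\tilde P$, and at least its value on $\C_b$ for $j\in\tilde Q$.

Let $J$ be $P'\cup Q'$ or $P\cup Q$, and let $X_J$ be the subspace on which these bounds are attained for all $j\in J$. It is a module over the subalgebra $\g_J$ with indices outside $J$, which is $\g$ or $\gl_N$, respectively. Clearly, $\tilde\cH_J=\bigotimes_k\tilde V^{(k)}_J$. For reasons of weight,
\begin{equation}\label{eq:kill}
 E_{ji}X_J=0\quad(j\in J\cap\tilde P,\ i\neq j),\qquad E_{ij}X_J=0\quad(j\in J\cap\tilde Q,\ i\neq j),
\end{equation}
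and the same holds for the corresponding entries of $T(u)$. It follows that $(X^{\tilde{\mathfrak u}})_J$ is the space of $(\tilde{\mathfrak u}\cap\g_J)$-invariants in $X_J$.

The space $\tilde V^{(k)}_J$ is an extreme eigenspace of a Cartan element $\sum_{j\in J}\pm E_{jj}$ in a simple module. It is therefore simple over the centraliser of that element, and hence over $\g_J$. On a purely odd space, $\mathbb S_\alpha$ gives the ordinary Schur module of $\alpha'$. So $W_J$ has highest weight $\Lambda$ for the first choice of $J$, and $\Lambda^{\rm t}$ for the second. Consequently, $\tilde V^{(k)}_J$ is $V^{(k)}$ or $L((\Lambda^{(k)})^{\rm t})$. Moreover, a module \eqref{eq:W} with given base is determined by $W_J$ whenever $W_J\neq0$. For the module $W$ attached to $\Lambda$, we thus obtain
\begin{equation}\label{eq:hom}
 \cM_\Lambda\cong\operatorname{Hom}_{\tilde{\mathfrak l}}(W,\tilde\cH^{\tilde{\mathfrak u}})\cong\cV^\sing_\nu,
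\end{equation}
where homomorphisms of either parity are allowed. These isomorphisms are compatible with all even $\tilde\g$-endomorphisms of $\tilde\cH$.

It remains to restrict the Berezinian $\tilde{\mathbb D}$ of $\tilde\cH$ to $\tilde\cH_J$. By \eqref{eq:kill}, the entries $T_{ij}$ with $i,j\notin J$ restrict to those of the monodromy matrix for $\g_J$, while $T_{jj}$ acts as $A$ for $j\in J\cap\tilde P$ and as $B$ for $j\in J\cap\tilde Q$. Order the indices with $J\cap\tilde P$ first and $J\cap\tilde Q$ last. Again by \eqref{eq:kill}, every monomial in \eqref{eq:Ber} with $l\geq1$ that involves an index from $J$ vanishes on $\tilde\cH_J$. On the space \eqref{eq:hom}, we therefore have
$$
 (1-A\tau)^r\,\mathbb D\,(1-B\tau)^r=\tilde{\mathbb D}=(1-A\tau)^{-p}\,D\,(1-B\tau)^{-q},
$$
as required.
\end{proof}

\subsection{Consequences of unitarity}

We call $\lambda\in\C^N$ \emph{dominant} if $\lambda_i-\lambda_j+j-i\notin-\Z_+$ for all $i<j$. The weights $\lambda^{(k)}$ are dominant by Lemma \ref{lem:unit}. The weight $\nu$ need not be, and we use a weaker property.

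Write $i\sim j$ if $\varphi_i$ and $\varphi_j$ have the same number of roots in every class. For a non-resonant chain, this means that $\lambda_i^{(k)}-\lambda_j^{(k)}\in\Z$ for all $k$. We call $\nu$ \emph{extremal} if the following hold:
\begin{enumerate}
\vspace{0.1cm}
\item[\Ea] $\nu_i-i>\nu_j-j$ whenever $i<j$ and $i\sim j$.
\vspace{0.2cm}
\item[\Eb] If $\nu'\geq\nu$, the numbers $\nu'_i-i$ are a permutation of the numbers $\nu_i-i$, and $\nu'_i\geq\nu'_{i+1}$ whenever $i\sim i+1$, then $\nu'=\nu$.
\end{enumerate}

\begin{lemma}\label{lem:extremal}
In the setting of Theorem \ref{thm:main}, the weight $\nu$ is extremal.
\end{lemma}
\begin{proof}
Up to a common shift, the numbers $\nu_i-i$ in the three blocks form the sets
$$
 X_1=\{-a-\alpha'_l+l\}_{l=1}^r,\qquad X_2=\{w_\mu-\mu+1\}_{\mu=1}^n,\qquad X_3=\{-b-n+\beta'_l-l+1\}_{l=1}^r.
$$
Within each block, they decrease strictly and all indices are equivalent. Call the chain \emph{right-long} if $\kappa_+\notin\Z$ at some site, and \emph{left-long} if $\kappa_-\notin\Z$ at some site.

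If the chain is not right-long, then the last two blocks are equivalent and $\cV$ is locally finite over the corresponding $\gl_{n+r}$. Since $\cV_\nu^\sing\neq0$, this gives $X_2>X_3$ elementwise. Likewise, $X_1>X_2$ if the chain is not left-long. This settles the case where it is neither.

Suppose $\kappa_+\notin\Z$ at site $k$. The weight $\Lambda$ of a singular vector is the sum of $\Lambda^{(k)}$ and weights of the other factors. By Lemma \ref{lem:unit}, $w_n+b_q>q-1$; that is, $X_2>h:=q-n-b_q$. On the other hand, $X_3\leq q-n-b$. As $\beta'_l=q$ for $l\leq\beta_q$, the set $X_3$ contains every number of its class in the interval $(h,q-n-b]$.

If the chain is not left-long, then $X_1>X_2>h$. If it is, then
$$
 b-a=\sum_k\big(\kappa_-^{(k)}+\kappa_+^{(k)}+w_1^{(k)}-w_n^{(k)}\big)>p+q-2,
$$
and so $X_1\geq1-p-a>q-n-b\geq X_3$. In both cases, \Ea{} follows, and $X_3$ consists of the $r$ smallest elements of its class in $X_1\cup X_2\cup X_3$.

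Now let $\nu'$ be as in \Eb. Its third block gives $r$ distinct elements of the same class, whose sum is at most that of $X_3$. So the third blocks of $\nu'$ and $\nu$ agree. If the chain is left-long, the mirror argument shows that the first blocks agree. The remaining indices are all equivalent, so the order of their entries is forced and $\nu'=\nu$. A chain that is only left-long is treated symmetrically.
\end{proof}

Part (1) of Theorem \ref{thm:main} is thus a consequence of the following result, which is proved in Sections \ref{sec:local}--\ref{sec:suff}.

\begin{theorem}\label{thm:glN}
Let $\lambda^{(1)},\dots,\lambda^{(L)}\in\C^N$ be dominant and non-resonant, and let $\nu\leq\sum_k\lambda^{(k)}$ be extremal. Then $D_y\mapsto D$ defines an isomorphism from $\cQ_\nu$ onto the Bethe algebra of $\cV^\sing_\nu$. This algebra is locally a complete intersection, and $\cV^\sing_\nu$ is free of rank one over it.
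\end{theorem}

\section{Local solutions}\label{sec:local}

In this section, we solve \Qa{} and \Qb{} near a single class $c$, for dominant non-resonant weights. Put $m=m(c)$. If $m>0$, the sites counted by $m$ share one weight $\lambda$, and we set
$$
 I=\{i\,|\,-\lambda_i\in c\},\qquad x_i=i-1-\lambda_i.
$$
If $m=0$, we set $I=\emptyset$. By dominance, $x_i$ is strictly increasing in $i\in I$. The polynomial $\varphi_i(u-i+1)$ has no root in $c$ unless $i\in I$, in which case it has the single root $x_i$, of order $m$.

Let $R$ be a finite-dimensional commutative local $\C$-algebra, $\cO=R\otimes\C\{t\}$ and $\cK=\cO[t^{-1}]$. By a \emph{function}, we mean a map $f:c\to\cK$, and we regard $f(x)$ as a germ at $u=x+t$. A function is \emph{regular} if its values lie in $\cO$, and a \emph{unit} if they lie in $\cO^\times$. We choose solutions of $\Phi_i(u)=\varphi_i(u-i+1)\Phi_i(u-1)$, defined over $\C$, such that
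$$
 \Phi_i(x)\in t^m\cO^\times\ \text{ if } i\in I \text{ and } x\geq x_i,\qquad \Phi_i(x)\in\cO^\times\ \text{ otherwise}.
$$

\subsection{Lattices of solutions}

Let $D=\sum_{k=0}^N(-1)^k\tm_k\tau^k$ have regular coefficients, with $\tm_0=1$ and with $\tm_N$ as in \eqref{eq:D} up to a unit. For $x\in c$, let $X_x$ be the free $\cO$-module of functions $f$ such that $Df=0$ and $f(x),\dots,f(x-N+1)\in\cO$. Its elements are regular at all points to the right of $x-N$. The recursion shows that $X_{x-1}\subseteq X_x$, with quotient $\cO/\tm_N(x)\cO$. This quotient is $\cO/t^m\cO$ if $x=x_i$ for some $i\in I$, and zero otherwise. We write $X^-\subseteq X^+$ for $X_x$ with $x$ far to the left and far to the right, respectively. Thus, $X^-$ consists of the solutions that are regular everywhere.

\begin{lemma}\label{lem:lattice}
Condition \Qb{} holds on $c$ if and only if $t^mX^+\subseteq X^-$. In particular, it involves only a bounded number of Taylor coefficients of the $\tm_k$ at finitely many points.
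\end{lemma}
\begin{proof}
Let $f_v\in X_v$ have the values $-1,0,\dots,0$ at $v,v-1,\dots,v-N+1$. Then $f_v,\dots,f_{v-N+1}$ form a basis of $X_v$. The function $x\mapsto G_{v-x}(x)$ vanishes for $x>v-N$, and $D$ sends it to the delta function at $v$. It therefore agrees with $f_v$ for $x<v$. Hence, \Qb{} holds if and only if every $t^mf_v$ is regular, which is the first claim. The second follows because $X^+$ and $X^-$ are related by a finite product of companion matrices.
\end{proof}

\subsection{Frames}

Consider tuples $Y=(Y_0,\dots,Y_{N-1})$ of functions, with $Y_N=1$, such that
\begin{equation}\label{eq:open}
 Y_0\text{ is a unit},\qquad Y_i(x)\in\cK^\times\text{ for all }x,\qquad Y_i(x)\in\cO^\times\text{ for almost all }x.
\end{equation}
We define $D_Y$ by \eqref{eq:Dy}, and call $Y$ a \emph{local solution} if $D_Y$ has regular coefficients and satisfies \Qb{} on $c$.

Let $e_1,\dots,e_N$ be regular functions, and let $\gamma\in\mathrm{GL}_N(\cO)$ agree with the identity matrix outside $I\times I$. Put
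$$
 f_j(u)=\Phi_j(u+N-1)e_j(u),\qquad F_i=\sum_j\gamma_{ij}f_j,
$$
\begin{equation}\label{eq:frame}
 W_i(u)=\det\big(F_j(u-k)\big)_{j>i,\ 0\leq k<N-i},\qquad
 Y_i(u+1)=\frac{W_i(u)}{\prod_{j>i}\Phi_j(u+i)}.
\end{equation}
We call $(e,\gamma)$ a \emph{frame} if $Y$ satisfies \eqref{eq:open}.

\begin{proposition}\label{prop:frame}
The functions $Y_i$ in \eqref{eq:frame} are regular. The tuples arising from frames are exactly the local solutions.
\end{proposition}
\begin{proof}
By the Cauchy--Binet formula, $W_i$ is an $\cO$-linear combination of Casoratians of families $(f_j)_{j\in J}$. Each $J$ agrees with $\{i+1,\dots,N\}$ outside $I$ and has the same number of elements in $I$. The row of $f_j$ in such a determinant is divisible by $\Phi_j(u+i)$. For $j<j'$ in $I$, the function $\Phi_j$ is divisible by $\Phi_{j'}$, since $x_j<x_{j'}$. Hence, $Y_i$ is regular.

Recall that if the last $N-i$ factors of $\prod_j(1-\chi_j\tau)$ annihilate $F_{i+1},\dots,F_N$, then
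$$
 W_i(u)=\chi_{i+1}(u)\chi_{i+2}(u-1)\cdots\chi_N(u-N+i+1)\,W_i(u-1).
$$
For $D_Y$, this says that the second formula in \eqref{eq:frame} holds up to a factor independent of $x$. Conversely, for a frame, $D_Y$ is the factorised operator determined by the flag of $F_N,\dots,F_1$.

Given a frame, Cramer's rule expresses each $\tm_k(u)$ as a maximal minor of the matrix $(f_j(u-l))_{0\leq l\leq N}$, divided by a unit multiple of $\prod_j\Phi_j(u-1)$. The $j$th row is divisible by $\Phi_j(u-1)$, so $\tm_k$ is regular. Since $Y_0$ is a unit, the $f_j$ form a basis of $X^-$, and dividing those with $j\in I$ by $t^m$ gives a basis of $X^+$. By Lemma \ref{lem:lattice}, $Y$ is a local solution.

Now let $Y$ be a local solution. Far to the right and far to the left, all $\chi_i$ take values in $\cO^\times$. Solving first-order equations there, we obtain bases $(F_j^+)$ of $X^+$ and $(F_j^-)$ of $X^-$ that are adapted to the factorisation, and whose Casoratians $W_i$ take unit values on the respective sides. The two bases are related by a triangular matrix. Comparing Casoratians shows that the coefficient of $F_j^+$ in $F_j^-$ lies in $t^m\cO^\times$ for $j\in I$, and in $\cO^\times$ otherwise. Set
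$$
 F_j=t^mF_j^+\quad(j\in I),\qquad F_j=F_j^-\quad(j\notin I).
$$
These functions lie in $X^-$ by Lemma \ref{lem:lattice}, and they form a basis of it by triangularity. After rescaling them by elements of $\cO^\times$, they satisfy \eqref{eq:frame}.

Let $X'$ be the $\cO$-span of the $F_j^+$ with $j\in I$, so that $X^+/X^-=X'/t^mX'$. For $j\in I$, choose $h_j\in X_{x_j}$ generating $X_{x_j}/X_{x_j-1}$. Altering it by an element of $X^-$, we may assume that $h_j\in X'$. The $h_j$ generate $X^+/X^-$, so they form a basis of $X'$ by Nakayama's lemma. Put $f_j=t^mh_j$ for $j\in I$, and $f_j=F_j$ otherwise. Each $f_j$ is regular, and for $j\in I$ it is divisible by $t^m$ at all $x\geq x_j-N+1$. So $f_j$ is divisible by $\Phi_j(u+N-1)$, and $F=\gamma f$ with $\gamma$ of the required form.
\end{proof}

\begin{corollary}\label{cor:local}
\textup{(1)} If $y$ is a tuple of rational functions such that $D_y$ satisfies \Qa{} and \Qb, then each $y_i$ is a polynomial.

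\textup{(2)} Local solutions lift along every surjection $R'\to R$ of finite-dimensional local algebras.
\end{corollary}
\begin{proof}
For (1), apply the proposition to each class. For (2), lift $e$ and $\gamma$ arbitrarily. For regular functions, \eqref{eq:open} depends only on the reduction modulo the maximal ideal of $R'$.
\end{proof}

\section{Necessity}\label{sec:nec}

We now show that every eigenvalue on $\cV^\sing_\nu$ comes from a solution of weight $\nu$. The first step allows for auxiliary sites, which are needed later.

\begin{proposition}\label{prop:poles}
Let the $\lambda^{(k)}$ be dominant, and let $\mu^{(1)},\dots,\mu^{(K)}$ be arbitrary, with $K\geq0$. Every eigenvalue on $\cV\otimes\bigotimes_l\nabla(\mu^{(l)})$ satisfies \Qa. It satisfies \Qb, with the bound $m(c)$ of $\cV$, on each class $c$ that contains none of the $-\mu_i^{(l)}$.
\end{proposition}
\begin{proof}
The first claim is clear. The complementary minor identity \cite[Theorem 1.10.7]{Mol07} can be written as
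\begin{equation}\label{eq:Jacobi}
 D=(-1)^N\tm_N(u)\,\tau^N\operatorname{cdet}\big(1-T(u+1)^{-1}\tau^{-1}\big).
\end{equation}
The MacMahon theorem for Manin matrices \cite{MR14} expresses the inverse of this column determinant through traces over symmetric powers. It gives
$$
 G_{N+k}(u)=(-1)^N\operatorname{tr}_{S^k\C^N}\Big(\tm_N(u+N+k)\,T^{[k]}(u+k)\cdots T^{[1]}(u+1)\Big)^{-1},
$$
where $T^{[j]}$ acts on the $j$th copy of $\C^N$. The operator in brackets is a product of the analogous operators for the individual sites, each of which preserves symmetric tensors. On $\nabla(\mu)$, the matrix $E=(E_{ij})$ satisfies $\prod_i(E-\mu_i-N+i)=0$, so the auxiliary sites contribute no poles in $c$. It therefore suffices to show that, for one site $L(\lambda)$, the inverse has only simple poles, in the classes of the numbers $x_i=i-1-\lambda_i$.

Regard each auxiliary space $\C^N$ as the dual vector representation. For dominant $\lambda$, the character of $L(\lambda)$ is the alternating sum of Verma characters over the integral Weyl group \cite{Jan79}. Tensor products with finite-dimensional modules thus obey the usual character rules for the integral root system. Their composition factors have dominant highest weights, and non-isomorphic ones have distinct central characters, so these tensor products are semisimple. By the Pieri rule, $S^k\C^N\otimes L(\lambda)$ is a sum of modules $L(\lambda-\eta)$ with $\eta\in\Z_+^N$ and
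\begin{equation}\label{eq:Pieri}
 x_i+\eta_i<x_j\qquad\text{whenever } i<j \text{ and } x_j-x_i\in\Z.
\end{equation}

Let $\mathsf P_{jl}$ be the flip of two auxiliary spaces, and $\mathsf X_j=E^{[j]}-\sum_{l>j}\mathsf P_{jl}$. On symmetric tensors,
\begin{equation}\label{eq:JM}
 (u+k+E^{[k]})\cdots(u+1+E^{[1]})=(u+k+\mathsf X_k)\cdots(u+k+\mathsf X_1).
\end{equation}
Here, $\mathsf X_j$ is the matrix $E$ evaluated on $(\C^N)^{\otimes(k-j)}\otimes L(\lambda)$. By the formula for the Casimir eigenvalues, $E$ acts on the summand $L(\mu-\epsilon_i)$ of $\C^N\otimes L(\mu)$ as $\mu_i+N-i$. With $v=u+N+k$, the one-site operator therefore acts on $L(\lambda-\eta)$ as
$$
 \prod_{i=1}^N\prod_{l=0}^{\eta_i}(v-x_i-l).
$$
By \eqref{eq:Pieri}, the roots of this polynomial are simple.
\end{proof}

For a module $X$ in the BGG category, we have $(X\otimes\nabla(\lambda))^\sing_\nu\cong X_{\nu-\lambda}$. Hence, if the degrees $d_i$ are fixed, the spaces $(X\otimes\bigotimes_k\nabla(\lambda^{(k)}))^\sing_\nu$ form an algebraic vector bundle over the space of highest weights.

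\begin{proposition}\label{prop:factor}
For arbitrary $\lambda^{(k)}$, every eigenvalue on $(\bigotimes_k\nabla(\lambda^{(k)}))^\sing_\nu$ equals $D_y$ for polynomials with $\deg y_i\leq d_i$. If $\nu'$ is the weight of any such $y$, the numbers $\nu'_i-i$ are a permutation of the numbers $\nu_i-i$.
\end{proposition}
\begin{proof}
If $y$ has weight $\nu'$, the operator obtained from $D_y$ by substituting $u^{-L}\tau$ for $\tau$ sends $u^s$ to $\prod_i(s-\nu'_i-N+i)\,u^{s-N}$ plus lower terms. So the second assertion is a Zariski-closed condition on the highest weights and the eigenvalue. The first is too, as the $y_i$ range over projective spaces.

The joint spectrum of commuting endomorphisms of a vector bundle is finite over the base, and each of its components dominates the base. It thus suffices to treat a Zariski-dense set of weights. Take $\lambda^{(k)}=\pi^{(k)}-z_k\one$, where the $z_k$ lie in distinct classes and consecutive parts of the partitions $\pi^{(k)}$ differ by more than $\sum_id_i$. The relevant weight spaces of $\nabla(\lambda^{(k)})$ and $L(\lambda^{(k)})$ then coincide. Proposition \ref{prop:known}(1) gives a rational tuple of weight $\nu$, which is polynomial by Proposition \ref{prop:poles} and Corollary \ref{cor:local}(1).
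\end{proof}

The next argument adapts the reproduction procedure of \cite{MuV03}.

\begin{proposition}\label{prop:nec}
Under the assumptions of Theorem \ref{thm:glN}, every eigenvalue on $\cV^\sing_\nu$ equals $D_y$ for a solution $y$ of weight $\nu$.
\end{proposition}
\begin{proof}
Among the tuples provided by Proposition \ref{prop:factor}, choose one of least total degree. It is a solution by Proposition \ref{prop:poles}, and its weight satisfies $\nu'\geq\nu$. By \Eb, we need only show that $\nu'_i\geq\nu'_{i+1}$ when $i\sim i+1$. In that case, $\chi_i/\chi_{i+1}=\vartheta(u)/\vartheta(u-1)$ for a rational function $\vartheta$ of degree $\nu'_i-\nu'_{i+1}$.

Fix a class and a frame for $y$ on it. Let $h$ be the Casoratian of $F_i,F_{i+2},\dots,F_N$, divided by $W_i$. As $I$ contains both or neither of $i$ and $i+1$, the function $h$ is regular far to the left and far to the right. The Desnanot--Jacobi identity gives
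$$
 h(u)-h(u-1)=\pm\frac{W_{i-1}(u)\,W_{i+1}(u-1)}{W_i(u)\,W_i(u-1)}.
$$
The right side satisfies the same first-order equation as $\vartheta$, and both take unit values far to the left. So they differ by a factor in $\cO^\times$. Summing over a long interval, we see that the polar parts of $\vartheta$ at the points of the class add up to zero.

As this holds for every class, $\vartheta(u)=H(u)-H(u-1)$ with $H$ rational. If $\deg\vartheta<0$, we can choose $\deg H<0$. Replacing $y_i(u)$ by $y_i(u)H(u-1)$ leaves $(1-\chi_i\tau)(1-\chi_{i+1}\tau)$ and all other factors unchanged. The new tuple is polynomial by Corollary \ref{cor:local}(1), contrary to minimality.
\end{proof}

\section{Sufficiency}\label{sec:suff}

It remains to show that every solution gives an eigenvalue, and to determine the generalised eigenspace.

\subsection{Uniqueness of the factorisation}

\begin{lemma}\label{lem:unique}
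For arbitrary $\lambda^{(k)}$, let $y$ be a tuple of monic polynomials whose weight satisfies \Ea.
\begin{enumerate}
\item[\rm(1)] Let $y'\neq y$ be a tuple of monic polynomials with $D_{y'}=D_y$, and let $i$ be the largest index with $y_i'\neq y_i$. Then $\deg y'_i>\deg y_i$.
\item[\rm(2)] On monic tuples of fixed degrees, the map $y'\mapsto D_{y'}$ has injective differential at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (1) fails. Then $\vartheta=y'_i(u+1)/y_i(u+1)$ is non-constant, of degree at most $0$. Cancel the common factors with index greater than $i+1$, and substitute $\chi_{i+1}^{-1}\tau$ for $\tau$. Since $\chi'_{i+1}/\chi_{i+1}=\vartheta(u)/\vartheta(u-1)$, we find that $\vartheta$ is annihilated by
$$
 \prod_{j=1}^{i+1}\Big(1-\frac{\chi_j}{\chi_{i+1}}\tau\Big).
$$
Each factor lowers degrees by at least one, and the last factor, $1-\tau$, does not annihilate $\vartheta$. So for some $j\leq i$, the $j$th factor annihilates a nonzero rational function of degree at most $j-i-1$. This forces $j\sim i+1$ and $\nu_j-\nu_{i+1}\leq j-i-1$, contradicting \Ea.

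For (2), let $\dot y$ be a nonzero vector in the kernel of the differential, with last nonzero entry $\dot y_i$. The same argument applies to $\vartheta=\dot y_i(u+1)/y_i(u+1)$.
\end{proof}

\subsection{A smooth family of solutions}

Assume the hypotheses of Theorem \ref{thm:glN}, and fix a solution $y^0$ of weight $\nu$. Let $S$ be the union of the classes of the roots of the $\varphi_i$ and the $y^0_i$. For $g=(g_1,\dots,g_N)$, let $D_{y,g}$ be the operator \eqref{eq:Dy} with $\varphi_i$ replaced by $\varphi_ig_i$. In \Qb, we retain the bounds $m(c)$ of $\cV$.

The coefficients of $D_{y,g}$ are polynomial in shifts of the $g_i$, and their denominators are products of shifts of the $y_i$. By Lemma \ref{lem:lattice}, there is therefore a monic polynomial $\Pi_y$ with the following property: if the $g_i$ are units on $S$, then the absence of poles in $D_{y,g}$ and the validity of \Qb{} on $S$ depend only on $g$ modulo $\Pi_y$. We can take $\Pi_y$ to be a fixed product of shifts of the $y_i$, times a fixed polynomial with roots in $S$. We may assume that $K:=\deg\Pi_y>2\sum_id_i$.

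Choose a monic polynomial $g_0$ of degree $K$ with simple roots outside $S$, and put $g^0=(g_0,\dots,g_0)$. Let $\cZ$ be the scheme of pairs $(y,g)$ of monic polynomials, with $\deg y_i=d_i$ and $\deg g_i=K$, such that the $g_i$ have no roots in $S$, and $D_{y,g}$ satisfies \Qa{} everywhere and \Qb{} on $S$. Near $y^0$, its fibre over $g^0$ is $\operatorname{Spec}\cQ_\nu$.

\begin{proposition}\label{prop:smooth}
The scheme $\cZ$ is smooth at $(y^0,g^0)$. This point is a limit of points $(y,g)\in\cZ$ with $y$ separated relative to the polynomials $\varphi_ig_i$.
\end{proposition}
\begin{proof}
Let $R'\to R$ be a surjection of finite-dimensional local algebras, and let $(y,g)$ be an $R$-point centred at $(y^0,g^0)$. On each class in $S$, solve the equations
\begin{equation}\label{eq:gh}
 g_i(u)=\frac{h_{i-1}(u+1)\,h_i(u-1)}{h_{i-1}(u)\,h_i(u)},\qquad h_N=1,
\end{equation}
successively for units $h_{N-1},\dots,h_0$. Then $Y_i=h_iy_i$ is a local solution with $D_Y=D_{y,g}$. Lift it to a local solution $Y'$ over $R'$, using Corollary \ref{cor:local}(2). By Weierstrass preparation, $Y_i'=h'_iy'_i$ on $S$, where the monic polynomials $y'_i$ lift the $y_i$ and the units $h'_i$ lift the $h_i$. Define $g'_i$ by \eqref{eq:gh}, and replace it by the unique monic polynomial of degree $K$ congruent to it modulo $\Pi_{y'}$. This gives an $R'$-point of $\cZ$ lifting $(y,g)$, and proves smoothness.

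For the second claim, take $R=\C$ and choose a frame for $(y^0,g^0)$ on each class in $S$. Add small constants to the entries of $\gamma$ in $I\times I$, and to the $e_j(x)$ for $x$ in a long finite interval. The germs involved are holomorphic on a fixed small disc $|t|<\varepsilon$. Let $y'_i$ be the monic polynomial whose roots are the zeros $x+t$ of the perturbed $Y_i$, and define $g'$ as above. As $Y_0$ has no zeros, we obtain a point of $\cZ$. It tends to $(y^0,g^0)$ as the constants tend to zero.

The value of $Y_i(x)$ at $t=0$ is a polynomial in the values of $e$ and $\gamma$ at $t=0$. This polynomial is nonzero. Indeed, $(1,\dots,1)$ gives the eigenvalue on the highest vector of $\cV$, so it comes from a frame by Propositions \ref{prop:poles} and \ref{prop:frame}. For generic constants, no zero therefore lies at $t=0$.

For $t\neq0$, the values $F_j(x)$ depend submersively on the constants. The $W_i(x)$ are distinct minors of the matrix of these values, so their product defines a reduced hypersurface. By Sard's theorem, for generic constants the punctured disc avoids the singular locus of this hypersurface and meets the rest transversally. The zeros $t$ of all the $Y_i(x)$ on one class are then simple and pairwise distinct. Hence, $y'$ is separated.
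\end{proof}

\subsection{Auxiliary sites}

For $g$ near $g^0$, write $g_i=\prod_{l=1}^K(u+\mu_i^{(l)})$, with the roots labelled so that each $\mu^{(l)}$ is a multiple of $\one$ at $g^0$. The spaces
$$
 \cM(g)=\Big(\cV\otimes\bigotimes_{l=1}^K\nabla(\mu^{(l)})\Big)^\sing_{\nu(g)},\qquad \nu(g)=\nu+\sum_l\mu^{(l)},
$$
form a holomorphic vector bundle. We call a pair $(y,g)$ \emph{good} if $y$ is a non-degenerate separated solution of \eqref{eq:BAE} for the polynomials $\varphi_ig_i$, and $\nu(g)_i-\nu(g)_j\notin\Z$ for $i\neq j$.

\begin{proposition}\label{prop:good}
Near $(y^0,g^0)$, the manifold $\cZ$ has dimension $NK$, and almost all its points are good. For a good pair, $D_{y,g}$ is an eigenvalue on $\cM(g)$ of multiplicity one.
\end{proposition}
\begin{proof}
Let $\cZ^\circ$ be the set of pairs with $g$ near $g^0$ and $y$ a separated solution of \eqref{eq:BAE}. For fixed $y$, these equations are $\sum_id_i$ independent linear conditions on the values of the $g_i$ at the roots. So $\cZ^\circ$ is a manifold of dimension $NK$. Since $K>2\sum_id_i$, we can keep these values fixed while freely varying the derivatives of the $g_i$ at the roots and their subleading coefficients. This varies the diagonal of the Jacobian matrix and the weight $\nu(g)$. Hence, almost all points of $\cZ^\circ$ are good.

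Good pairs give eigenvalues by Proposition \ref{prop:known}(3), so they lie in $\cZ$ by Proposition \ref{prop:poles}. By continuity, $\cZ^\circ\subseteq\cZ$. Thus, $\cZ^\circ$ is the open subset of $\cZ$ on which $y$ is separated. By Proposition \ref{prop:smooth}, its complement near $(y^0,g^0)$ is a proper analytic subset. This proves the first assertion.

Let $(y,g)$ be good. Embed $\cM(g)$ in the singular space of a product of $L+K$ dual Verma modules, and perturb all highest weights generically. By Proposition \ref{prop:known}(2), applied to partitions with large gaps, all eigenvalues then have multiplicity one. By Proposition \ref{prop:factor}, they come from tuples $y'$ with $\deg y'_i\leq d_i$. Condition \Ea{} is vacuous at $(y,g)$. So Lemma \ref{lem:unique}(1) and the compactness of projective space show that $y'\to y$ for every eigenvalue tending to $D_{y,g}$. Such a $y'$ solves the perturbed Bethe equations, and it is unique by non-degeneracy. The multiplicity of $D_{y,g}$ is therefore one.
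\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glN}]
Put $D^0=D_{y^0,g^0}$. Near $g^0$, let $\cM'$ be the summand of the bundle $\cM$ formed by the generalised eigenspaces for eigenvalues close to $D^0$. It is nonzero, because good pairs accumulate at $(y^0,g^0)$.

By Proposition \ref{prop:factor}, Lemma \ref{lem:unique}(1) and compactness, each eigenvalue on $\cM'(g)$ is $D_{y,g}$ with $y$ close to $y^0$. By Proposition \ref{prop:poles}, $(y,g)\in\cZ$. As $\cZ$ and the space of tuples $g$ have equal dimension, the points that are not good project to a set of measure zero. So for almost all $g$, every eigenvalue on $\cM'(g)$ has multiplicity one.

Let $\mathcal A$ be the analytic local ring of $\cZ$ at $(y^0,g^0)$. By Lemma \ref{lem:unique}(2), it is a quotient of the ring of convergent power series in the coefficients of $D-D^0$ and $g-g^0$. That ring acts on the germs of sections of $\cM'$ by functional calculus. The ideal of $\cZ$ acts as zero on almost all fibres, and hence acts as zero. The germs of sections thus form a finitely generated $\mathcal A$-module, on which the $NK$ coefficients of $g-g^0$ are a regular sequence. Since $\mathcal A$ is regular of dimension $NK$, this module is free by the Auslander--Buchsbaum formula. Its rank is one, as the generic multiplicity is one.

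Setting $g=g^0$, we conclude that $\cM'(g^0)$ is free of rank one over $\mathcal A/(g-g^0)$. This ring is the local ring of $\cQ_\nu$ at $y^0$. It is a complete intersection, and it is generated by the coefficients of $D_y$.

We next identify $\cM'(g^0)$. For $\mu\in\C$, there is an exact sequence
$$
 0\to L(\mu\one)\to\nabla(\mu\one)\to\bigoplus_{i<N}\nabla(\mu\one-\epsilon_i+\epsilon_{i+1}),
$$
where $L(\mu\one)$ is one-dimensional. Replace one auxiliary factor $\nabla(\mu\one)$ by the $i$th summand on the right, and suppose that $D^0$ is an eigenvalue on the resulting singular space of weight $\nu(g^0)$. Proposition \ref{prop:factor} gives a tuple $y'$ for that chain with $\deg y'_j\leq d_j-\delta_{ij}$. Multiplying $y'_i$ by $u+\mu$ turns it into a tuple $y''$ with $D_{y'',g^0}=D^0$ and $\deg y''_j\leq d_j$. As $-\mu\notin S$, we have $y''\neq y^0$, contradicting Lemma \ref{lem:unique}(1).

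Hence, $\cM'(g^0)$ lies in $\cV\otimes\bigotimes_lL(\mu^{(l)})$, where the auxiliary sites merely multiply $T(u)$ by $g_0(u)$. It is therefore the generalised eigenspace of $D_{y^0}$ in $\cV^\sing_\nu$. By Proposition \ref{prop:nec} and Lemma \ref{lem:unique}(1), every generalised eigenspace arises in this way from exactly one solution. Summing over the solutions proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Proposition \ref{prop:transp}, Lemma \ref{lem:extremal} and Theorem \ref{thm:glN}. A local Artinian complete intersection has a one-dimensional socle, so the joint eigenspaces in each $\cM_\Lambda$ are one-dimensional. Suppose that $\cM_\Lambda$ and $\cM_{\Lambda'}$ share an eigenvalue, and choose $r$ large enough for both. We obtain solutions $y,y'$ with extremal weights and $D_y=D_{y'}$. Applying Lemma \ref{lem:unique}(1) to each of them gives $y=y'$, and so $\Lambda=\Lambda'$. This proves part (2).
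\end{proof}

\section{Hermitian chains}\label{sec:herm}

\subsection{Simplicity of the spectrum}

\begin{proof}[Proof of Theorem \ref{thm:herm}]
The chain is non-resonant, so it suffices to show that the Bethe algebra of $\cV^\sing_\nu$ is closed under adjoints for a definite Hermitian form.

We use the notation of Proposition \ref{prop:transp}, and extend \eqref{eq:star} to $\tilde\g$ by the same formula. Each $\tilde V^{(k)}$ has a real highest weight, so it carries a non-degenerate contravariant Hermitian form. On the $W$-isotypic part of $\tilde\cH^{\tilde{\mathfrak u}}$, the product form is the tensor product of a non-degenerate form on $W$ and a form on the middle space in \eqref{eq:hom}. Restriction to $\cH$ shows that the latter form is definite. Restriction to $\cV$ then shows that the product of the Shapovalov forms is definite on $\cV^\sing_\nu$.

Let $\lambda$ be the real transposed weight of the sites, and write $T(u)=\prod_k(u-z_k+E^{(k)})$ on $L(\lambda)^{\otimes L}$. As $\lambda$ has at most two distinct entries, the module $\C^N\otimes L(\lambda)$ in the proof of Proposition \ref{prop:poles} has at most two summands. So $(E-\theta_1)(E-\theta_2)=0$ for some real $\theta_1,\theta_2$. With $\theta=\theta_1+\theta_2$, the product $(v+E)(-v-\theta+E)$ is scalar. The adjoint of $T_{ij}(u)$ is $T'_{ji}(\bar u)$, where
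$$
 T'(v)=(v+z_L+E^{(L)})\cdots(v+z_1+E^{(1)})
$$
is a scalar multiple of $T(-v-\theta)^{-1}$. The adjoints of the transfer matrices of $T$ are thus the transfer matrices of $T'$. By \eqref{eq:Jacobi}, these belong to the Bethe algebra.
\end{proof}

\subsection{The $\mathcal N=4$ spin chain}\label{sec:SYM}

Let $p=q=2$ and $n=4$. The field-strength multiplet $V$ is the unitary module with top weight $(-1,-1;1,1,0,0;0,0)$ and even top vector. Its tensor square is multiplicity-free, $V\otimes V=\bigoplus_{j\geq0}V_j$. The spin $j$ is determined by $j(j+1)=\Omega_0-\Omega$, where $\Omega=\sum_{i,l}s_lE_{il}\otimes E_{li}$ and $\Omega_0$ is its value on the top vector.

Single-trace operators of length $L\geq2$ are the vectors of $V^{\otimes L}$ fixed by the graded cyclic shift. In units of $g_{\rm YM}^2N_c/8\pi^2$, their planar one-loop anomalous dimensions are the eigenvalues of
$$
 \mathsf H=2\sum_{k\in\Z/L\Z}\mathsf h(j_{k,k+1}),\qquad \mathsf h(j)=1+\frac12+\dots+\frac1j;
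$$
see \cite{Bei04,BS03}. With $\ell=r+2=N/2$, the transposed weight of $V$ is $(1^\ell,0^\ell)$. So $V$ is rectangular, $\varphi_i=(u+1)^L$ for $i\leq\ell$, and $\varphi_i=u^L$ for $i>\ell$. For a solution $y$, with $\tm_\ell$ the corresponding coefficient of $D_y$, we set
$$
 \Theta_y(u)=\frac{\tm_\ell(u)}{\big(u(u-1)\cdots(u-\ell+1)\big)^L}.
$$

\begin{theorem}\label{thm:SYM}
Let $V_\Lambda$ occur in $V^{\otimes L}$. The number of distinct solutions of \Qa{} and \Qb{} of weight $\nu$ equals the multiplicity of $V_\Lambda$. Each solution $y$ determines one copy of $V_\Lambda$, and the isotypic component is the direct sum of these copies. The copy consists of single-trace operators if and only if $\Theta_y(-1)=1$, and $\mathsf H$ acts on it as $\Theta_y'(-1)/\Theta_y(-1)$.
\end{theorem}
\begin{proof}
Only the last sentence is not covered by Theorems \ref{thm:main} and \ref{thm:herm}. By \eqref{eq:kill}, the two-site operator $\Omega$ of $\tilde\g$ restricts to those of $\g$ and $\gl_N$, up to additive constants. The cyclic shift also restricts. So \eqref{eq:hom} identifies $\mathsf H$ and the shift with the same operators for the $\gl_N$-chain on $\Lambda^\ell\C^N$. There, the summand of spin $j$ in the tensor square has highest weight $(2^{\ell-j},1^{2j},0^{\ell-j})$, and the flip acts on it as $(-1)^j$.

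The auxiliary space of $\tm_\ell$ is the dual of $\Lambda^\ell\C^N$, which is isomorphic to $\Lambda^\ell\C^N$ up to a character. The antisymmetric analogue of \eqref{eq:JM} writes the fused Lax operator as $\prod_{i=1}^\ell(u-\ell+1+\mathsf X_i)$. After division by $u(u-1)\cdots(u-\ell+1)$, it acts on the summand of spin $j$ as
$$
 \prod_{i=1}^j\frac{u+1+i}{u+1-i}.
$$
At $u=-1$, this is the flip, and its logarithmic derivative is $2\mathsf h(j)$. Now take the trace of the product over all sites. Its value at $u=-1$ is the cyclic shift, and its logarithmic derivative there is $\mathsf H$.
\end{proof}

\begin{remark}
If the $y_i$ have no integer roots, then $\Theta_y(u)=y_\ell(u+1)/y_\ell(u)+O((u+1)^L)$ near $u=-1$. Writing the roots of $y_\ell$ as $-\frac12+\mathrm i u_k$, we recover the familiar zero-momentum condition and the energy $\sum_k(u_k^2+\frac14)^{-1}$. Theorem \ref{thm:SYM} also covers the singular solutions, for which these expressions are undefined.
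\end{remark}

\end{document}
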